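\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\w}{\mathrm w}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\lessapprox}
\newcommand{\gp}{\gtrapprox}
\newcommand{\red}{\mathsf r}
\newcommand{\blue}{\mathsf b}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title[From minimal to uniform spanning forests]{From minimal to uniform spanning forests: random spanning trees in random environment on $\Z^d$}
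\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{disordered system, minimal spanning forest, uniform spanning forest, high-dimensional percolation}
\subjclass[2020]{Primary: 60K35; Secondary: 60K37, 82B43, 82B44}

\begin{document}

\begin{abstract}
We determine how the random spanning tree in random environment (RSTRE) crosses over from the minimal to the uniform spanning forest on $\Z^d$, for $d\ge 11$ and for sufficiently spread-out lattices with $d>6$. Uniformly in the inverse temperature $\beta\ge1$, two vertices at distance $N$ lie in the same tree of the local limit with probability $N^{4-d}\min\{\beta,N^2\}$, up to powers of $\log N$. The trees are therefore six-dimensional below the length scale $\sqrt\beta$ and four-dimensional above it. This confirms, in high dimensions, the crossover length predicted by Read. We also show that above this scale the underlying resistor network has conductivity $\beta^{-2}e^{-\beta p_c}$, again up to logarithms.
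\end{abstract}

\maketitle

\section{Introduction}

Give $\Z^d$ the edges $\{x,y\}$ with $0<\|x-y\|_1\le r_0$, where $r_0\ge1$ is fixed. Attach to the edges independent uniform labels $\omega_e\in[0,1]$, with joint law $\P$, and let $e$ have conductance $\exp(-\beta\omega_e)$. The \emph{random spanning tree in random environment} (RSTRE) of a finite box is the spanning tree chosen with probability proportional to the product of its conductances. As the box grows, it converges locally to a random spanning forest $\cF$ of $\Z^d$. Free and wired boundary conditions give the same limit, because the conductances are bounded away from $0$ and $\infty$ \cite[Chapters 9 and 10]{LP16}. We write $\bP$ for probabilities given $\omega$, and $\hP=\hP_\beta=\E[\bP(\cdot)]$ for the averaged law.

The model was introduced by Makowiec, Salvi and Sun \cite{MSS24} and by K\'usz \cite{K24} to interpolate between the uniform spanning tree ($\beta=0$) and the minimum spanning tree ($\beta=\infty$). On the complete graph with $n$ vertices, Makowiec \cite{Mak24} showed that the local limit changes abruptly at $\beta=n^{1+o(1)}$; see also \cite{K26}. For lattices at fixed $\beta$ see \cite{MSS23,Mak25}. Question~7 of \cite{MSS24} asks what happens on lattices beyond the low disorder regime.

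On $\Z^d$ the two ends of the interpolation differ in dimension. For $d\ge5$ the uniform spanning forest has infinitely many trees \cite{Pem91}, and joins two vertices at distance $N$ with probability of order $N^{4-d}$ \cite{BKPS04}. For the minimal spanning forest, Newman and Stein \cite{NS96} predicted infinitely many trees in high dimensions, and Jackson and Read \cite{JR10} predicted that these are six-dimensional. Both predictions were proved very recently in \cite{MSF26}, where the connection probability is shown to be of order $N^{6-d}$. Between the two ends, Read \cite{Rea05} argued that the forest should look uniform beyond a crossover length $\beta^{\nu}$, where $\nu$ is the correlation length exponent of percolation. In high dimensions $\nu=1/2$. We prove this prediction for the connection probability, which we identify for all values of $\beta$ and $N$.

\subsection{Main results}

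Let $p_c$ be the critical value of Bernoulli bond percolation, and let $\tau_p(x,y)$ be its two-point function. Throughout the paper we assume that
\begin{equation}\label{T}\tag{T}
d>6\qquad\text{and}\qquad \tau_{p_c}(x,y)\asymp (1+|x-y|)^{2-d}.
\end{equation}
This holds for $r_0=1$ and $d\ge11$ \cite{Har08,FH17}, and for every $d>6$ if $r_0$ is large \cite{HHS03}. It is also the assumption of \cite{MSF26}. Write $x\sim y$ if $x$ and $y$ lie in the same tree of $\cF$.

\begin{theorem}\label{T:main}
There is a constant $C$, depending only on the lattice, such that the following holds for all $\beta\ge1$ and all $x\in\Z^d$ with $N=|x|\ge C$.
\begin{enumerate}[label=\roman*)]
\item If $\beta\le N^2$, then
\[
(\log N)^{-C}\,\beta N^{4-d}\le \hP_\beta(0\sim x)\le(\log N)^{C}\,\beta N^{4-d}.
\]
\item If $\beta\ge N^2$, then
\[
(\log N)^{-C}\, N^{6-d}\le \hP_\beta(0\sim x)\le(\log N)^{C}\, N^{6-d}.
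\]
\end{enumerate}
\end{theorem}

Summing over $x$ shows that the apparent dimension of a tree takes every value between $4$ and $6$.

\begin{corollary}
If $\beta=N^{\gamma}$ with $\gamma\ge0$, then the expected number of vertices within distance $N$ of the origin that lie in the tree of the origin is $N^{4+\min\{\gamma,2\}+o(1)}$.
\end{corollary}

Our second result concerns the electric network itself. The critical path analysis of \cite{AHL71} predicts that its conductivity is $e^{-\beta p_c}$ to exponential order. For $d\le6$ the prefactor is predicted to be $\beta^{-(d-2)\nu}$ \cite{LeD89,TH89}, which equals $\beta^{-2}$ at the upper critical dimension.

\begin{theorem}\label{T:cond}
There is a constant $C$ such that, for $N\ge C$ and $1\le\beta\le N^2(\log N)^{-C}$, the following holds with probability at least $1-N^{-d}$. The effective conductance between $\{|x|\le N\}$ and $\{|x|>2N\}$, for the conductances $\exp(-\beta\omega_e)$, is within a factor $(\log N)^C$ of
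\[
\beta^{-2}e^{-\beta p_c}N^{d-2}.
\]
\end{theorem}

We expect that the logarithmic factors in both theorems can be removed, but we do not prove this.

\subsection{Outline and proof ideas}

Up to a constant, $\hP(x\sim y)$ is the probability that two independent random walks in the same environment meet. Edges whose labels are much smaller than $p_c-1/\beta$ act as short circuits, and edges whose labels are much larger than $p_c+1/\beta$ are hardly ever used once an alternative exists. A walk therefore first descends, like an invasion, to the infinite percolation cluster at level $p_c+1/\beta$. On the way it visits about $\beta^2$ vertices and travels a distance of about $\sqrt\beta$. Afterwards it moves between \emph{cells} of volume $\beta^2$, diameter $\sqrt\beta$ and spatial density $\beta^{-3}$. Section~\ref{S:prelim} sets up this picture.

A cube of side $\sqrt\beta$ contains about $\beta^{(d-6)/2}$ interpenetrating cells. A renormalization that records only one crossing of each cube thus loses a power of $\beta$. The main step of the paper, Proposition~\ref{P:link}, shows that the cells in a cube are as well connected as the vertices of an expander. In Section~\ref{S:low} we deduce a Poincar\'e inequality and heat kernel bounds that are sharp in $\beta$, and with them the low disorder estimates. Section~\ref{S:high} treats meetings during the descent, which dominate at high disorder, and completes the proof of Theorem~\ref{T:main}.

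Several ideas come from earlier work. Lemma~\ref{L:cap} combines the differential inequality of \cite{DT16} with a sprinkling argument of the type used in \cite{Hut23,DERST26}; for capacities in high-dimensional percolation see \cite{ASS25}. Lemma~\ref{L:janson} adapts the proof of Janson's inequality in \cite{BS89}. The route from Poincar\'e inequalities to heat kernel bounds on percolation clusters is that of \cite{Bar04}. Section~\ref{S:high} has the same plan as \cite{MSF26} at $\beta=\infty$: condition on the first exploration for the upper bound, and make both explorations reach a common critical cluster for the lower bound. The recent work \cite{GHL26}, on the diffusivity and the metric of slightly supercritical clusters, is close in subject to Section~\ref{S:low}. We use no result of \cite{MSF26} or \cite{GHL26}.

\subsection{Notation}

We write $|x|$ for the supremum norm, $\langle x\rangle=\max\{|x|,1\}$ and $g(x)=\langle x\rangle^{2-d}$. Let $B(x,r)$ be the ball in this norm, and $B(r)=B(0,r)$. The degree of the lattice is $\Delta$. The set $\partial A$ consists of the edges $e=(e^-,e^+)$ with $e^-\in A$ and $e^+\notin A$. For a function $f$ we put $f(A)=\sum_{a\in A}f(a)$. Constants $c,C$ depend only on the lattice and on constants fixed earlier, and never on $\beta$.

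Most statements involve a sufficiently large scale $L$, and we put $\ell=\log L$. We write $a\lp b$ if $a\le \ell^Cb$, and $a\approx b$ if $a\lp b\lp a$. A quantity is \emph{negligible} if it is $O(L^{-k})$ for every $k$, uniformly in the other parameters. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Union bounds over $L^C$ events are taken without comment. Statements about all clusters, paths, cubes or finite sets are restricted to those near $B(L^{10})$. If $L^C$ events have negligible $\hP$-probability, then by Markov's inequality they have, w.o.p., negligible $\bP$-probability.

\section{Preliminaries}\label{S:prelim}

\subsection{Electric networks and spanning forests}

Multiplying all conductances by a constant does not change $\cF$. From now on we use
\[
\w(e)=e^{\beta(p_c-\omega_e)},\qquad \cE(F)=\sum_{e}\w(e)\big(F(e^+)-F(e^-)\big)^2,
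\]
and we write $\cE_A(F)$ for the sum over the edges inside $A$. Let $X$ and $Y$ be continuous-time walks from $x$ and $y$ that cross $e$ at rate $\w(e)$ and are independent given $\omega$. They are transient. We say that they \emph{meet} if their ranges intersect. By Wilson's algorithm, $\bP(x\sim y)$ is the probability that $Y$ hits the loop erasure of $X$. Lyons, Peres and Schramm \cite[Lemma 1.2]{LPS03} compared this with the meeting probability for arbitrary transient Markov chains, and their result gives
\begin{equation}\label{eq:LPS}
2^{-8}\,\bP(X\text{ and }Y\text{ meet})\le\bP(x\sim y)\le\bP(X\text{ and }Y\text{ meet}).
\end{equation}

An edge is \emph{$p$-open} if $\omega_e\le p$. The next lemma is standard; compare \cite{K24,MSS24}.

\begin{lemma}\label{L:barrier}
Let $V$ be finite, and suppose that a $p$-open path joins $v\in V$ to $V^c$. The probability that the walk from $v$ crosses an edge with label above $p+s$, up to and including its exit from $V$, is at most $\Delta|V|^2e^{-\beta s}$.
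\end{lemma}

\begin{proof}
The expected time spent at any vertex before the exit is at most the effective resistance from $v$ to $V^c$. This is at most $|V|e^{\beta(p-p_c)}$. Multiply by the rates of the at most $\Delta|V|$ directed edges in question.
\end{proof}

\subsection{Coupling to percolation}

Let $\cC_p(x)$ be the $p$-open cluster of $x$, and let $B_p(x,r)$ be the ball in its graph metric. For $p>p_c$ let $\cI_p$ be the unique infinite cluster, with $\cI_p=\Z^d$ if $p\ge1$. Put $\chi(p)=\E|\cC_p(0)|$ and $\eps_0=\min\{p_c,1-p_c\}/4$. We regard $\tau_p$ as an operator, and write $\tau^H_p$ for the two-point function in a subgraph $H$. We use the following consequences of \eqref{T}, for $0<\eps\le 2\eps_0$:
\begin{gather}
\chi(p_c-\eps)\asymp\eps^{-1},\qquad \P(0\in\cI_{p_c+\eps})\le C\eps,\qquad \P(|\cC_{p_c}(0)|\ge n)\le Cn^{-1/2},\label{eq:MF}\\
\tau_{p_c-\eps}(0,x)\le Cg(x)e^{-c\sqrt\eps|x|},\label{eq:HMS}\\
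\P\big(\max_y|\cC_{p_c}(y)\cap B(r)|\ge tr^4\big)\le Cr^{d-6}e^{-ct}.\label{eq:Aiz}
\end{gather}
See \cite{AN84,BA91} for \eqref{eq:MF}, \cite[Theorem 1.1]{HMS23} for \eqref{eq:HMS}, and \cite{Aiz97} or \cite[Lemma 4.4]{KN11} for \eqref{eq:Aiz}. By \cite{KN09}, uniformly over all subgraphs of the lattice,
\begin{equation}\label{eq:KN}
\P\big(B_{p_c}(x,r)\ne B_{p_c}(x,r-1)\big)\le C/r .
\end{equation}

We also need three general facts. For $q<p_c$ and $f\ge0$, the tree-graph inequality \cite{AN84} gives $\E[f(\cC_q(x))^k]\le(2k-3)!!\,\chi(q)^{k-1}\|\tau_qf\|_\infty^k$. Hence
\begin{equation}\label{eq:tree}
\P\big(f(\cC_q(x))\ge t\chi(q)\|\tau_qf\|_\infty\big)\le2e^{-t/4}.
\end{equation}
Given the $p$-open edges, a $p$-open path of length $r$ is $q$-open with probability $(q/p)^r$. Hence
\begin{equation}\label{eq:thin}
\P\big(y\in B_p(x,r)\big)\le(p/q)^r\tau_q(x,y)\qquad(q\le p),
\end{equation}
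and in particular $\E|B_{p_c}(x,r)|\le Cr$ for $r\ge1$. Finally, if $\xi_i\in[0,b]$ are adapted random variables with conditional means at most $a$, then the exponential Markov inequality gives
\begin{equation}\label{eq:conc}
\P\big(\xi_1+\dots+\xi_n>2an+b\ell^2\big)\le e^{-\ell^2}.
\end{equation}

\begin{lemma}\label{L:paths}
Let $L^{-2}\le\eps\le\eps_0$ and $\eta\ge L^{-2}$. The following hold w.o.p.
\begin{enumerate}[label=\roman*)]
\item Every $(p_c-\eps)$-cluster has at most $\ell^2\eps^{-2}$ vertices and diameter at most $\ell^2\eps^{-1/2}$ in $\Z^d$. Its simple open paths have length at most $\ell^2/\eps$.
\item Every simple $(p_c+\eta)$-open path of length $r\le L^3$ has at most $C\eta r+\ell^2$ edges with label above $p_c-\eta$. If $\eta\le2\eps_0$, its diameter is at most $C(\eta r+\ell^2)\eta^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on volume and diameter follow from \eqref{eq:tree}, \eqref{eq:HMS} and \eqref{eq:thin}. Put $\chi=\chi(p_c-\eps)$, and divide $[0,p_c-\eps]$ into $O(1/\eps)$ intervals of length at most $1/(2\Delta\chi)$. By the BK inequality, the probability that some simple $(p_c-\eps)$-open path from a given vertex has $j$ labels in a given interval is at most $2^{-j}$. Taking $j=\lceil\ell^{3/2}\rceil$ completes i).

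For ii), consider the first $j$ edges of the path with labels above $p_c-\eta$. The segments preceding them are $p_c$-open. Their lengths are at most $k_ir/j$, for positive integers with $k_1+\dots+k_j\le2j$. There are at most $4^j$ such sequences, and $\prod k_i\le2^j$. By the BK inequality, such a path starts from a given vertex with probability at most $(C\eta r/j)^j$.
\end{proof}

\begin{lemma}\label{L:sparse}
Let $\eta\ge L^{-2}$. W.o.p., every finite subset $A$ of a $(p_c+\eta)$-cluster satisfies, for all $z$ and all $r\ge1$,
\[
|A\cap B(z,r)|\le C(\ell^4r^4+\eta r^d),\qquad \|\tau_{p_c}1_A\|_\infty\le\ell^5\big(1+\eta^{1-2/d}|A|^{2/d}\big).
\]
\end{lemma}

\begin{proof}
The second bound follows by summing $r^{2-d}\min\{|A|,\ell^4r^4+\eta r^d\}$ over dyadic $r$. For the first we may assume $\eta\le\eps_0$. Put $p=p_c+\eta$, $\rho=\lceil1/\eta\rceil$ and $B=B(z,r)$.

Given the $p$-open edges, each vertex of $B_p(x,2\rho)\cap B$ lies in $\cC_{p_c}(x)$ with probability at least $c$. So with probability at least $c/2$, a proportion $c/2$ of them do. By \eqref{eq:Aiz}, w.o.p.\ $|B_p(x,2\rho)\cap B|\le\ell^2r^4$ for all $x$.

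Call $x$ \emph{deep} if $B_p(x,\rho)\ne B_p(x,\rho-1)$. A cluster that contains a vertex which is not deep is covered by the previous bound. It remains to bound the number $Z$ of deep vertices in $B$. A geodesic remains a geodesic when other edges are closed, so \eqref{eq:KN} shows that $x$ is deep with probability at most $C\eta$ in every subgraph. Revealing their balls one after another, we see that $j$ given vertices are deep and have disjoint balls $B_p(\cdot,\rho)$ with probability at most $(C\eta)^j$. W.o.p., the number of such ordered $j$-tuples in $B$ is at least $(Z-j\ell^2r^4)_+^j$. Markov's inequality with $j=\lceil\ell^2\rceil$ finishes the proof.
\end{proof}

\subsection{Blocks and cells}\label{SS:cells}

Fix a constant $a\ge3$, let $1/L\le\eps\le\eps_0$, and put $\eta=\ell^a\eps$. We call the $(p_c-\eps)$-clusters \emph{blocks}, and the $(p_c+\eta)$-open edges between distinct blocks \emph{links}. A block is \emph{large} if it has at least $n_*=\delta\eta^{-2}$ vertices, and \emph{small} otherwise. Here $\delta>0$ is a small constant chosen below.

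The \emph{cell} $U(K)$ of a block $K$ is the union of $K$ and of the small blocks that can be reached from $K$ by links, passing through small blocks only. A \emph{route} from $K$ is a self-avoiding path in the multigraph of blocks and links that starts at $K$, ends at another large block, and has only small blocks in between. Let $\Sigma(K)$ be the set of links that lie on routes from $K$. It contains every link in $\partial U(K)$.

\begin{lemma}\label{L:cells}
W.o.p., every block $K$ satisfies
\[
|U(K)|\lp\eps^{-2},\qquad \diam U(K)\lp\eps^{-1/2},\qquad|\Sigma(K)|\lp1 .
\]
\end{lemma}

\begin{proof}
If $n_*\le1$, then $U(K)=K$ and $\eps\gp1$, so Lemma~\ref{L:paths} suffices. Otherwise let $K_0$ be the block of a given vertex, and explore from it in breadth-first order as follows. From $K_0$, and from each small block found, test the edges that lead to undiscovered vertices one at a time. Whenever the edge is a link, reveal the new block. This produces a tree of blocks $K_0,K_1,\dots$, which contains all blocks on routes from $K_0$. Given the past, a test succeeds with probability at most $C\eta$, and a new block is dominated by an independent $(p_c-\eps)$-cluster of the full lattice.

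By \eqref{eq:MF}, the conditional mean of $\min\{|K_i|,n_*\}$ is at most $C\sqrt{n_*}$. Each block other than $K_0$ therefore has on average at most $C\sqrt\delta\le1/2$ children. So w.o.p.\ the tree has depth at most $\ell^2$, which gives the bound on the diameter. By \eqref{eq:conc}, w.o.p.\ the blocks $K_0,\dots,K_J$ give rise to at most $\Delta|K_0|+CJ\sqrt{n_*}+\Delta n_*\ell^2$ tests. For small $\delta$, at most $J/2+\ell^C/\eps$ of these succeed. Hence $\lp1/\eps$ blocks are found in total. By Lemma~\ref{L:paths} and \eqref{eq:conc} their total volume is $\lp\eps^{-2}$, and so $\lp1$ of them are large.

Next we count the lattice edges between distinct discovered blocks. Their number is $\sum_if_i(K_i)$, where $f_i(z)$ is the number of neighbours of $z$ in $K_0\cup\dots\cup K_{i-1}$. By Lemma~\ref{L:sparse}, w.o.p.
\[
\|\tau_{p_c}f_i\|_\infty\lp1+\eps^{1-6/d}\lp1,
\]
and we stop counting if this bound fails. Then $f_i(K_i)$ has conditional mean $\lp1$, and w.o.p.\ it is $\lp1/\eps$ by \eqref{eq:tree}. So \eqref{eq:conc} gives $\sum_if_i(K_i)\lp1/\eps$. At the end of the exploration, the untested edges among these are links independently with probability at most $C\eta$. Thus w.o.p.\ only $\lp1$ links between discovered blocks lie outside the tree.

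If a route uses a link of the tree, then the subtree beyond this link contains either a large block or an endpoint of a link outside the tree. Since the depth is at most $\ell^2$, we get $|\Sigma(K_0)|\lp1$.
\end{proof}

\subsection{Reaching the infinite cluster}

For $p>p_c$, let $W_p$ be the union of the $p$-clusters that $X$ visits before it hits $\cI_p$. Define
\[
\capa(A)=\sup\{\mu(A):\ \mu\ge0\text{ has finite support in }A,\ \tau_{p_c}\mu\le1\}.
\]
For finite $A$ we have $\capa(A)\ge|A|/\|\tau_{p_c}1_A\|_\infty\ge c|A|^{1-2/d}$.

\begin{lemma}\label{L:cap}
For all $\beta$, all $t>0$ and $0<\eps\le\eps_0$, we have $\hP(\capa(W_{p_c+\eps})>t)\le e^{-c\eps^2t}$.
\end{lemma}

\begin{proof}
Put $p=p_c+\eps$ and $q=p_c+\eps/2$. We first show that every finite set $A$ satisfies
\begin{equation}\label{eq:escape}
\sum_{e\in\partial A}\P\big(e^+\text{ has an infinite $q$-cluster in }A^c\big)\ge c\eps\capa(A).
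\end{equation}
Let $s\uparrow p_c$ along a sequence for which $h(v)=\lim(\tau_s^{A^c}1)(v)/\chi(s)\in[0,1]$ exists for all neighbours $v$ of $A$. Apply the BK inequality at the last exit of a path from $A$. For $a\in A$ this gives
\[
\chi(s)\le|A|+\sum_{e\in\partial A}\tau_{p_c}(a,e^-)\,(\tau_s^{A^c}1)(e^+).
\]
Dividing by $\chi(s)$, taking the limit and summing against $\mu(a)$, we get $\capa(A)\le\sum_{e\in\partial A}h(e^+)$. In the same way, the first exit from a finite set $S$ with $v\in S\subset A^c$ gives
\[
\varphi(S):=\sum_{e\in\partial S,\ e^+\notin A}\tau^S_{p_c}(v,e^-)\ge h(v).
\]
Let $f(u)$ be the probability that $v$ is joined to $B(n)^c$ by a $u$-open path in $A^c$. The differential inequality of \cite{DT16}, which is valid on every graph, states that $f'(u)\ge(1-f(u))\inf_S\varphi(S)$ for $u\ge p_c$. Hence $f(q)\ge1-e^{-\eps h(v)/2}$ for all $n$, and \eqref{eq:escape} follows.

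Now grow a union $A$ of $q$-clusters, starting from $\cC_q(x)$ and stopping when $A$ is infinite. If some $e\in\partial A$ is untested, test whether $\omega_e\le p$, and if so add $\cC_q(e^+)$. If all edges of $\partial A$ have been tested, then $A$ is a union of $p$-clusters. In that case reveal the labels of all edges touching $A$, run $X$ until it leaves $A$, and add the $q$-cluster of its position.

The label of an untested edge of $\partial A$ is only known to exceed $q$. So a test of $e$ stops the process with conditional probability at least $\eps/2$ times the term of $e$ in \eqref{eq:escape}. Let $H_k$ be the sum of these lower bounds over the first $k$ steps. Then $e^{H_k}1\{\text{not stopped}\}$ is a supermartingale. If $\capa(W_p)>t$, then at some step $A$ is finite, has capacity above $t$, and has no untested boundary edge. The terms in \eqref{eq:escape} decrease as $A$ grows, so $H_k\ge c\eps^2t$ at that step. The maximal inequality concludes the proof.
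\end{proof}

In particular, for $\eps\ge1/L$, w.o.p.
\begin{equation}\label{eq:crude}
|W_{p_c+\eps}|\le C(\ell^2\eps^{-2})^{d/(d-2)}\le L^3 .
\end{equation}
Letting $x$ vary, we see that the same bound holds for every finite $(p_c+\eps)$-cluster.

\begin{lemma}\label{L:descent}
Fix $\kappa\ge0$. Let $1/L\le\eps\le\eps_0$, $\beta\eps\ge\ell^{-\kappa}$, $p=p_c+\eps$ and $x\in B(L^3)$. W.o.p.\ under $\hP$,
\[
|W_p|\lp\eps^{-2},\qquad\diam W_p\lp\eps^{-1/2},\qquad\|\tau_{p_c}1_{W_p}\|_\infty\lp1 .
\]
Moreover, after hitting $\cI_p$ and until leaving $B(L^{10})$, the walk uses only $(p+\ell^2/\beta)$-open edges.
\end{lemma}

\begin{proof}
The last assertion is Lemma~\ref{L:barrier}. If $\eps>\eps_0/2$, the others follow from \eqref{eq:crude}. Otherwise let $S$ be the union of the $p$-clusters visited from the hitting time of $\cI_{p_c+2\eps}$ until just before the hitting time of $\cI_p$. Then $W_p\subset W_{p_c+2\eps}\cup S$. As there are $O(\ell)$ dyadic scales, it suffices to prove the three bounds for $S$.

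Put $\eta=\ell^{\kappa+3}\eps$. By the last assertion, applied with $2\eps$, the set $S$ is connected by $(p_c+\eta)$-open edges. Lemmas~\ref{L:cap} and~\ref{L:sparse} give
\[
|S|\le\capa(S)\,\|\tau_{p_c}1_S\|_\infty\lp\eps^{-2}\big(1+\eps^{1-2/d}|S|^{2/d}\big).
\]
Since $d>6$, we obtain $|S|\lp\eps^{-2}+\eps^{-(d+2)/(d-2)}\lp\eps^{-2}$, and then $\|\tau_{p_c}1_S\|_\infty\lp1$. Finally, $S$ is a union of blocks connected by links, of which $\lp1$ are large. It is covered by the cells of these large blocks, or by a single cell if there are none. Lemma~\ref{L:cells} therefore bounds its diameter.
\end{proof}

\section{Low disorder}\label{S:low}

In this section we study the walk at distances beyond $\sqrt\beta$. Section~\ref{SS:link} is about percolation only. In Sections~\ref{SS:poincare} and~\ref{SS:heat} we turn its result into estimates for the walk, and in Section~\ref{SS:late} we apply these to two walks.

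\subsection{Expansion of the infinite cluster}\label{SS:link}

\begin{lemma}\label{L:janson}
Let $q<p_c$ and let $H$ be a subgraph of the lattice. Colour each vertex $v$ of $H$ red with probability $\red(v)$ and blue with probability $\blue(v)$, all independently, where $\red$ has finite support. The probability that no $q$-cluster of $H$ contains both colours is at most
\[
\exp\Big(-\langle\red,\tau^H_q\blue\rangle+\big(\|\tau_q\red\|_\infty+\|\tau_q\blue\|_\infty\big)\langle\tau_q\red,\tau_q\blue\rangle\Big).
\]
\end{lemma}

\begin{proof}
Order the support of $\red$. Let $E_a$ be the event that $a$ is red and its cluster $K$ contains a blue vertex. Let $E'_a\subset E_a$ require in addition that $K$ has no other red vertex, and put $F_a=\bigcap_{a'<a}E_{a'}^c$. Given $K$ and $E_a'$, the event $F_a$ becomes the corresponding event in $H\setminus K$, whose probability is at least $\P(F_a)$. Hence
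\[
\P(E_a\mid F_a)\ge\P(E'_a)\ge\red(a)\,\E\big[\blue(K)-\blue(K)^2-\red(K)\blue(K)\big].
\]
The tree-graph inequality gives $\sum_a\red(a)\E[f(K)\blue(K)]\le\|\tau_qf\|_\infty\langle\tau_q\red,\tau_q\blue\rangle$ for $f\ge0$. It remains to multiply the factors $1-\P(E_a\mid F_a)$.
\end{proof}

\begin{proposition}\label{P:link}
There is a constant $\kappa$ with the following property. Let $2/L\le\eps\le\ell^{-\kappa}$ and $p=p_c+\eps$. Then there is an integer $R$ with $\eps^{-1/2}\le R\lp\eps^{-1/2}$ such that w.o.p.:
\begin{enumerate}[label=\roman*)]
\item Every cube of side $R$ contains $\approx\eps^{1-d/2}$ vertices of $\cI_p$.
\item Let $A,B\subset\cI_p$ lie in a cube of side $3R$ and have at least $n\ge1$ vertices each. Then there is an integer $k\ge1$ with $k\gp\eps^2n$ such that, for every set $D$ of fewer than $k$ edges, some $(p+\eps)$-open path of length $\lp1/\eps$ joins $A$ to $B$ and avoids $D$.
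\end{enumerate}
\end{proposition}

The idea is to grow $A$ and $B$ from at most $k$ sources each, and then to connect them. The probability of failure will be small enough for a union bound over the sources and over $D$.

\begin{proof}
No exponent of $\ell$ in this proof depends on $\kappa$, which is chosen last. Put
\[
\lambda=\ell^6,\qquad n_0=\lambda^{13}\eps^{-2},\qquad n_1=\lfloor\eps^{1-d/2}\rfloor .
\]
Call a set $V$ \emph{thin} if $\|\tau_{p_c}1_V\|_\infty\le\lambda$. By Lemma~\ref{L:sparse}, w.o.p.\ every subset of $\cI_{p+\eps}$ with at most $n_1$ vertices is thin.

\smallskip
\emph{Step 1: choice of sources.} Apply Lemma~\ref{L:cells} with $a=3$. From the block of any $v\in\cI_p$ there is an infinite self-avoiding path of blocks and $p$-open links. It meets a large block every $\lp1$ steps, since its pieces between large blocks are routes. Together with Lemma~\ref{L:paths}, this gives a radius $r\lp1/\eps$ such that w.o.p.\ $|B_p(v,r)|\ge n_0$ for all $v\in\cI_p$.

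Let $|D|<k$, and write $B^D$ for balls in the $p$-open graph with $D$ removed. Call $v\in\cI_p$ \emph{poor} if $|B^D(v,2r)|<n_0$. Then $B^D(v,r)$ contains an endpoint $u$ of an edge of $D$, and $v\in B^D(u,r)\subset B^D(v,2r)$. So there are at most $2(k-1)n_0$ poor vertices.

Suppose that $A\subset\cI_p$ and $|A|>3(k-1)n_0$. Greedily choose up to $k$ vertices of $A$ that are not poor and have disjoint balls $B^D(\cdot,2r)$. If we find fewer than $k$, their balls of radius $4r$ cover all vertices of $A$ that are not poor. In both cases we obtain a set of \emph{sources} $S\subset A$ with
\begin{equation}\label{eq:sources}
|S|\le k,\qquad|B^D(S,4r)|\ge kn_0/2 .
\end{equation}

\emph{Step 2: growth.} Put
\[
\zeta=\eps/\lambda^3,\quad q=p_c-\zeta,\quad\chi=\chi(q),\quad s=\zeta/\lambda^3,\quad h=\zeta^2/\lambda^2,\quad J=\lceil d\ell\lambda^5\rceil .
\]
Note that $Js\le\eps/2$. We may therefore couple $\omega$ with $J$ percolations of density $s$ and one of density $s'\le\eps/2$, called \emph{layers}, so that all their edges are $(p+\eps)$-open. The layers are independent of each other and of $(\min\{\omega_e,p\})_e$.

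Fix $k\le n_1/n_0$, a set $S$ with $|S|\le k$, and $D$ with $|D|<k$. Let $A_0$ consist of the first $\lceil kn_0/2\rceil$ vertices in a breadth-first exploration of $B^D(S,4r)$, if there are that many. Given $A_i$, let $H$ be the lattice with $A_i$ and $D$ removed. Colour a vertex of $H$ red if it is joined to $A_i$ by an edge of layer $i+1$ that is not in $D$. Obtain $A_{i+1}$ by exploring and adding the $q$-clusters in $H$ of the red vertices, one vertex at a time. Stop as soon as there are $n_1$ vertices. Only edges touching the current set are ever examined.

Suppose that $A_i$ is thin, and let $\mathcal N$ be the set of vertices that may become red. Decompose a path from $a\in A_i$ at its last edge in $D\cup\partial A_i$, use the BK inequality, and sum over $a$ and the endpoint. This gives
\[
\chi|A_i|\le\lambda|A_i|+2\lambda|D|\chi+\lambda\Delta\sum_{v\in\mathcal N}(\tau_q^H1)(v).
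\]
The first two terms add up to at most $\chi|A_i|/2$. Apply Lemma~\ref{L:janson} with $\blue\equiv h$, noting that $s\le\red\le\Delta s$ on $\mathcal N$. The main term is at least $csh\chi|A_i|/\lambda\ge ch|A_i|\lambda^{-4}$. The error term is at most
\[
C(s\lambda+h\chi)\,s|A_i|h\chi^2\le Ch|A_i|\lambda^{-5}.
\]
Hence the total volume $Z$ of the red clusters satisfies $\E(1-h)^Z\le\exp(-ch|A_i|\lambda^{-4})$, given the past. Therefore
\[
\P\big(Z<\lambda^{-5}|A_i|\big)\le\exp(-ch|A_i|\lambda^{-4})\le e^{-ck\lambda}.
\]
There are at most $L^{Ck}$ choices of $(S,D,i)$. So w.o.p., for all $k$, $D$ and $S\subset\cI_p$ satisfying \eqref{eq:sources}, the volume grows by a factor $1+\lambda^{-5}$ at each step until it reaches $n_1$. This takes at most $J$ steps. We call the final set $A_*$. By Lemma~\ref{L:paths}, each of its vertices is joined to $S$ by a $(p+\eps)$-open path that avoids $D$, has length at most $4r+J(1+\ell^2/\zeta)\lp1/\eps$, and has diameter $\lp\eps^{-1/2}$.

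\smallskip
\emph{Step 3: proof of} i). By Lemma~\ref{L:descent}, used with $\beta=2/\eps$, every vertex is within distance $\lp\eps^{-1/2}$ of $\cI_{p_c+\eps/2}$. Steps 1 and 2, with $\eps/2$ in place of $\eps$ and with $k=1$, then give at least $n_1$ vertices of $\cI_p$ within distance $\lp\eps^{-1/2}$. This determines $R$. The upper bound follows from Lemma~\ref{L:sparse}.

\smallskip
\emph{Step 4: connection.} Fix $D$ and two sets of at most $k$ sources in a cube of side $3R$, and condition on the two explorations of Step 2. We may suppose that they produce disjoint thin sets $A_*$ and $B_*$ of size $n_1$, whose union has diameter at most a deterministic $R'$ with $R\le R'\lp R$. Put
\[
s'=\lambda^{-4}R'^{-2},\qquad\Gamma=\sum_{a\in A_*,\,b\in B_*}g(a-b)\ge n_1^2R'^{2-d}\gp\eps^{1-d/2}.
\]
The BK inequality gives $\tau_{p_c}-\tau_{q'}\le C(p_c-q')\,g*g$, and $g*g(z)\le C\langle z\rangle^{4-d}$. So with $q'=p_c-cR'^{-2}$ and $c$ small, we have $\tau_{q'}(a,b)\ge cg(a-b)$ on $A_*\times B_*$.

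Let $H$ be the lattice with $A_*$, $B_*$ and $D$ removed. Colour a vertex of $H$ red or blue if an edge of the last layer, not in $D$, joins it to $A_*$ or to $B_*$ respectively. Let $n_2$ be the number of edges between $A_*$ and $B_*$ that are not in $D$. A path from $A_*$ to $B_*$ uses an edge of $D$, or one of these $n_2$ edges, or passes from $A_*$ to $B_*$ through $H$. By the BK inequality and thinness,
\[
c\Gamma\lambda^{-2}\le|D|+n_2+s'^{-2}\langle\red,\tau_{q'}^H\blue\rangle .
\]
Let $k_*=\lfloor\ell^{-C_1}\eps^{3-d/2}\rfloor$ with $C_1$ large, and suppose that $k\le k_*$. Then the term $|D|$ can be dropped. If $n_2\ge c\Gamma\lambda^{-2}$, the last layer misses all the direct edges with probability at most $\exp(-cs'\Gamma\lambda^{-2})$. Otherwise apply Lemma~\ref{L:janson}. Its main term is at least $cs'^2\Gamma\lambda^{-2}$, and its error term is at most $Cs'\lambda\cdot s'^2R'^2\Gamma=Cs'^2\Gamma\lambda^{-3}$. In both cases the connection fails with probability at most
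\[
\exp(-cs'^2\Gamma\lambda^{-2})\le\exp(-\ell^{-C}\eps^{3-d/2})\le e^{-k\ell^2},
\]
and we can again take a union bound. The connecting path has length $\lp1/\eps$ by Lemma~\ref{L:paths}.

Take $C_1$ so large that also $k_*\le n_1/n_0$, and then $\kappa$ so large that $k_*\ge1$. This is possible because $d>6$. Then ii) holds with $k=\min\{k_*,\lceil n/(3n_0)\rceil\}$. Indeed, $n\lp\eps^{1-d/2}$ by i), so $k\gp\eps^2n$.
\end{proof}

\subsection{A Poincar\'e inequality}\label{SS:poincare}

For the rest of Section~\ref{S:low} we assume $1\le\beta\le\sqrt L$, and we put
\[
\eps=\ell^{-\kappa}/\beta,\quad\eta=\ell^3/\beta,\quad p=p_c+\eps,\quad\cI=\cI_p,\quad M=\beta^{(d-6)/2},\quad\Lambda=B(L^2).
\]
Blocks and cells refer to these values of $\eps$ and $\eta$. We work on the event that the preceding estimates on the environment hold. Edges between blocks have conductance at most $e$, and those that are not links have conductance at most $e^{-\ell^3}$. So Lemma~\ref{L:cells} gives
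\begin{equation}\label{eq:cut}
\w(\partial U(K))\lp1\qquad\text{for every block }K .
\end{equation}
Call an edge \emph{slow} if its label exceeds $p_c-\eta$. By Lemma~\ref{L:paths}, a simple $(p+\eps)$-open path of length $\lp\beta$ has $\lp1$ slow edges. Each of them has resistance at most $e^2$, and the other edges have negligible total resistance.

For each $v\in\cI$ choose a large block $K(v)\subset\cI$ as follows. It is the block of $v$ if that block is large, and otherwise the end of a route of $p$-open links from the block of $v$. Then $v\in U(K(v))$, and a path of resistance $\lp1$ in this cell joins $v$ to any $z\in K(v)$. Hence every function $F$ satisfies
\begin{equation}\label{eq:osc}
(F(v)-F(z))^2\lp\cE_{U(K(v))}(F),\qquad z\in K(v).
\end{equation}

A \emph{node} is a vertex of $\cI$ that is an endpoint of a link in $\Sigma(K')$ for some large block $K'$. If such a node lies in the cell of a large block $K$, then $K'$ is $K$ or the end of a route from $K$. So $U(K)$ contains $\lp1$ nodes. Similarly, each vertex lies in the cells of $\lp1$ large blocks. Define a measure on $\cI$ by
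\[
m(v)=\beta^{-2}+1\{v\text{ is a node}\},
\]
and write $\|\cdot\|$ for the norm of $L^2(m)$. Tile $\Z^d$ by cubes of side $R$, and let $\bar F(y)$ be the unweighted average of $F$ over the vertices of $\cI$ in the tile of $y$.

\begin{lemma}\label{L:poincare}
W.o.p., $m(Q)\approx M$ for every tile $Q$, and every $F$ that vanishes outside $\Lambda$ satisfies
\begin{align}
\|F-\bar F\|^2&\lp\cE(F),\label{eq:P1}\\
\beta^{-3}\sum_y\big(\bar F(y+z)-\bar F(y)\big)^2&\lp(1+|z|^2/\beta)\,\cE(F),&&z\in\Z^d,\label{eq:P2}\\
F(v)^2&\lp\cE(F)+\|F\|^2,&&v\in\cI.\label{eq:P3}
\end{align}
\end{lemma}

\begin{proof}
Large blocks have $\gp\beta^2$ vertices. By Proposition~\ref{P:link}~i), $\lp M$ large blocks of $\cI$ lie within distance $\lp\sqrt\beta$ of a tile. This gives $m(Q)\approx M$. Averaging \eqref{eq:osc} over $z$ gives \eqref{eq:P3}.

Let $Q$ be a cube of side $3R$, and let $Q^*$ be the concentric cube of side $\ell^CR$. Let $A,B\subset\cI\cap Q$ have at least $n$ vertices each, and suppose that $\min_AF-\max_BF\ge b\ge0$. Apply Proposition~\ref{P:link}~ii) repeatedly, with $D$ the set of slow edges on the paths found so far. We obtain $j$ simple paths from $A$ to $B$ that share no slow edge, where $\beta^{-2}n\lp j\le L^d$. They lie in $Q^*$ by Lemma~\ref{L:paths}. By the Cauchy--Schwarz inequality, each path gives
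\[
b^2\lp\sum_{e\text{ slow on the path}}\w(e)\big(F(e^+)-F(e^-)\big)^2+L^{-d}\cE_{Q^*}(F).
\]
Summing over the paths yields $\beta^{-2}b^2\lp\cE_{Q^*}(F)/n$.

Let $c_Q$ be a median of $F$ on $\cI\cap Q$. The last bound applies with $b$ equal to the $n$-th largest value of $(F-c_Q)_+$, or of $(F-c_Q)_-$. Summing over $n$, we get
\[
\beta^{-2}\sum_{v\in\cI\cap Q}(F(v)-c_Q)^2\lp\cE_{Q^*}(F).
\]
Now sum over the cubes $Q$ that are concentric with a tile. Each edge lies in $\lp1$ of the cubes $Q^*$, so
\begin{equation}\label{eq:P0}
\beta^{-2}\sum_{v\in\cI}(F(v)-\bar F(v))^2+M\sum_{Q',Q''\text{ adjacent tiles}}\big(\bar F|_{Q'}-\bar F|_{Q''}\big)^2\lp\cE(F).
\end{equation}
Since $\beta^{-3}R^d\approx M$, chaining along tiles gives \eqref{eq:P2}. For a node $v$ and $z\in K(v)$, write
\[
F(v)-\bar F(v)=[F(v)-F(z)]+[F(z)-\bar F(z)]+[\bar F(z)-\bar F(v)].
\]
Square, average over $z$, and sum over the nodes. The first term is controlled by \eqref{eq:osc} and the overlap bounds above, and the other two by \eqref{eq:P0}. This proves \eqref{eq:P1}.
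\end{proof}

\subsection{Heat kernel bounds}\label{SS:heat}

Kill $X$ when it leaves $\Lambda$. Extend $m$ by zero outside $\cI$, and define
\[
\sigma_t=\inf\Big\{u:\int_0^um(X_{u'})\,du'>t\Big\},\qquad Z_t=X_{\sigma_t}.
\]
The chain $Z$ on $\cI\cap\Lambda$ is reversible with respect to $m$. Its Dirichlet form is $\cE$, evaluated at the harmonic extension that vanishes outside $\Lambda$. For $y\in\Lambda$ and $b\in\cI$ put $p_t(y,b)=\bP_y(Z_t=b)/m(b)$. For $z\notin\cI$ put $p_t(y,z)=\bE_z[p_t(y,Z_0)]$. The Green function $G$ of the killed walk is symmetric. Hence, for all $y,z\in\Lambda$, the expected time spent at $z$ after $\sigma_t$ by the walk from $y$ is $\int_t^\infty p_s(y,z)\,ds$.

\begin{lemma}\label{L:unit}
W.o.p., the following hold for every starting point $y\in\Lambda$ and every $1\le t\le L^5$, except with negligible $\bP$-probability. The blocks visited up to time $\sigma_t$ have total volume $\lp\beta^2t$, and lie within distance $\lp\sqrt{\beta t}$ of $y$.
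\end{lemma}

\begin{proof}
Let first $t=1$. We divide the walk into rounds of three stages.
\begin{enumerate}[label=(\alph*)]
\item Run until $\cI$ is hit, at a vertex $v$.
\item Run until a node $u$ is hit.
\item Run until the cell of the block of $u$ is left.
\end{enumerate}
Lemma~\ref{L:descent} controls stage (a), and shows that the walk then changes blocks only through links. We claim that stage (b) ends inside $U(K(v))$. Take the path of blocks from $K(v)$ to the block of $v$, which lies in $\cI$. Let $e$ be the last link by which the walk leaves a block of this path, up to its exit from $U(K(v))$. Follow the path to $e$, cross $e$, and continue along the loop erasure of the remaining blocks of the walk. This is a route from $K(v)$, so $e^-$ is a node, and the claim follows.

Each round therefore visits blocks of total volume $\lp\beta^2$ and moves a distance $\lp\sqrt\beta$. The time spent at $u$ in stage (c) is exponential, with mean $\gp1$ by \eqref{eq:cut}. Since $m(u)\ge1$, the time $\sigma_1$ is reached within $\lp1$ rounds, except with negligible probability.

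For general $t$, the volume bound follows from the Markov property. For the distance, replace the jumps of $(Z_n)_{n\ge0}$ that are longer than $b=\ell^C\sqrt\beta$ by holding. This preserves reversibility, and changes the law up to time $L^5+1$ by a negligible amount. By the Carne--Varopoulos bound \cite[Chapter 13]{LP16}, the modified chain moves from $a$ to $a'$ in $n$ steps with probability at most $C\beta\exp(-|a-a'|^2/(2b^2n))$. Sum over $a'$ and $n\le t$, and use the case $t=1$ between integer times.
\end{proof}

\begin{proposition}\label{P:heat}
There is $t_0$ with $1\le t_0\lp1$ such that w.o.p., for all $t\ge t_0$, $y,z\in\Lambda$ and $a\in\cI\cap\Lambda$,
\begin{gather}
p_t(y,z)\lp M^{-1}t^{-d/2},\label{eq:diag}\\
\int_t^\infty p_s(y,z)\,ds\lp\beta^2\big(\sqrt{\beta t}+|y-z|\big)^{2-d},\label{eq:green}\\
\sum_bm(b)G(a,b)^2=\int_0^\infty sp_s(a,a)\,ds\lp1.\label{eq:bubble}
\end{gather}
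\end{proposition}

\begin{proof}
Let $F$ vanish outside $\Lambda$, with $\sum_v m(v)|F(v)|\le1$. Then $\sum_y|\bar F(y)|\lp\beta^3$. By \eqref{eq:P1}, $\|F\|^2\lp\cE(F)+\beta^{-3}\sum_y\bar F(y)^2$. Use \eqref{eq:P2} to compare $\bar F$ with its averages over balls of radius $\sqrt{\beta s}$. This gives the Nash inequality
\[
\|F\|^2\le\alpha s\,\cE(F)+\alpha M^{-1}s^{-d/2}\quad\text{for all }s\ge1,\qquad\text{where }\alpha=\ell^C .
\]
The function $u(t)=p_{2t}(a,a)=\|p_t(\cdot,a)\|^2$ has derivative $-2\cE(p_t(\cdot,a))$. Hence
\[
u(t+t')\le e^{-2t'/(\alpha s)}u(t)+\alpha M^{-1}s^{-d/2}.
\]
Since $u(0)\le\beta^2$, the choice $s=1$ gives $u(\alpha\ell^2)\le2\alpha/M$. For $t\ge\alpha\ell^2$, the choice $s=t/(d\alpha)$ gives $u(2t)\le e^{-2d}u(t)+\ell^CM^{-1}t^{-d/2}$. By induction, \eqref{eq:diag} holds on the diagonal of $\cI$, with $t_0=2\alpha\ell^2$. It extends to all $y,z$ by the Cauchy--Schwarz inequality and averaging.

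By Lemma~\ref{L:unit}, $p_s(y,z)$ is negligible for $1\le s\le\ell^{-C}|y-z|^2/\beta$. Integrating \eqref{eq:diag} over the remaining times gives \eqref{eq:green}. Finally, \eqref{eq:P3} implies the resolvent bound $\int_0^\infty e^{-s}p_s(a,a)\,ds\lp1$. As $p_s(a,a)$ decreases in $s$, this and \eqref{eq:diag} give \eqref{eq:bubble}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cond}]
Take $L=N^4$. We must show that the minimum of $\cE(F)$, over all $F$ equal to $1$ on $B(N)$ and to $0$ outside $B(2N)$, is $\approx\beta^{-2}N^{d-2}$. For such an $F$, \eqref{eq:P2} with $|z|=\lceil4N\rceil$ gives $\beta^{-3}N^d\lp N^2\beta^{-1}\cE(F)$. This is the lower bound.

Conversely, let $F(y)=\bP_y(Z_t\in B(3N/2))$ with $t=\ell^{-C}N^2/\beta\ge1$. By Lemma~\ref{L:unit}, $F\ge3/4$ on $B(N)$ and $F\le1/4$ outside $B(2N)$. The spectral theorem gives $\cE(F)\le m(B(3N/2))/t\lp\beta^{-2}N^{d-2}$. Truncating $2F-1/2$ to $[0,1]$ gives the upper bound.
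\end{proof}

\subsection{Meetings beyond the crossover scale}\label{SS:late}

\begin{lemma}\label{L:late}
Let $x,y\in B(L)$ and $t\ge t_0$. The $\hP$-probability that some vertex of $B(L^2/2)$ is visited both by $X$ after time $\sigma_t$ and by $Y$, where both walks are killed on leaving $\Lambda$, is
\[
\lp\beta\big(\sqrt{\beta t}+|x-y|\big)^{4-d},
\]
up to a negligible term.
\end{lemma}

\begin{proof}
A walk that is in a cell $U\subset\Lambda$ must later leave it. Bounding the probability of this by the expected number of exits, we get from \eqref{eq:cut} and \eqref{eq:green} that, for each $z\in U$,
\begin{equation}\label{eq:hit}
\bP_x(X\text{ visits }U\text{ after }\sigma_t)\le\sum_{e\in\partial U}\w(e)\int_t^\infty p_s(x,e^-)\,ds\lp\beta^2\big(\sqrt{\beta t}+|x-z|\big)^{2-d}.
\end{equation}
By Lemma~\ref{L:barrier}, after $\sigma_t$ the walk $X$ stays in $\cI_{p_c+\eta/2}$. This set is covered by the cells of large blocks.

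Consider first the part of $Y$ after its own time $\sigma_{t_0}$. By \eqref{eq:MF}, the expected number of large blocks per vertex is $\lp\beta^{-3}$. Apply \eqref{eq:hit} to both walks, and sum over the large blocks. The result has expectation
\[
\lp\beta^{-3}\beta^4\sum_z\big(\sqrt{\beta t}+|x-z|\big)^{2-d}g(z-y)\le C\beta\big(\sqrt{\beta t}+|x-y|\big)^{4-d}.
\]

Consider next the part of $Y$ up to $\sigma_{t_0}$. Once it has hit $\cI_{p_c+\eta/2}$, it changes blocks only through links. By Lemma~\ref{L:unit} it visits $\lp1$ large blocks. Its intersection with $\cI_{p_c+\eta/2}$ is therefore covered by $\lp1$ cells within distance $\lp\sqrt\beta$ of $y$. By \eqref{eq:hit}, these contribute $\lp\beta^2(\sqrt{\beta t}+|x-y|)^{2-d}$, which is smaller.
\end{proof}

\begin{lemma}\label{L:lowlower}
Let $N=|x|$ be large and let $1\le\beta\le N^3$. Then
\[
\hP(0\sim x)\ge(\log N)^{-C}\beta\big(\sqrt\beta+N\big)^{4-d}.
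\]
\end{lemma}

\begin{proof}
Take $L=N^6$, and put $t=\ell^{C_2}(1+N^2/\beta)\ge4t_0$ and $\Theta=M^{-1}t^{2-d/2}$. Until we fix $C_2$, the exponents hidden in $\lp$ do not depend on it. Let $\phi_y(b)=\int_t^{2t}p_s(y,b)\,ds$ for $b\in\cI$. For $y\in B(L^2/2)$, Lemma~\ref{L:unit} shows that $\phi_y$ has $m$-integral at least $t/2$ on a ball of measure $\lp Mt^{d/2}$. Hence $\|\phi_y\|^2\gp\Theta$.

We show that $\phi_{y+x}$ is close to $\phi_y$ for most $y$. Put $F_b(y)=\int_{t-t_0}^{2t-t_0}p_s(y,b)\,ds$, so that $\phi_y(b)=\bE_y[F_b(Z_{t_0})]$. The spectral theorem and \eqref{eq:diag} give $\cE(F_b)\lp\Theta/t$. The density of $Z_{t_0}$ with respect to $m$ is $\lp1/M$, and is negligible beyond distance $\ell^C\sqrt\beta$ from $y$. By Jensen's inequality, \eqref{eq:P1} and \eqref{eq:P2}, up to negligible terms,
\[
\beta^{-3}\sum_{y\in\Lambda}\big(\phi_y(b)-\bar F_b(y)\big)^2\lp\frac1{\beta^3M}\sum_{y}\ \sum_{a:\,|a-y|\le\ell^C\sqrt\beta}m(a)\big(F_b(a)-\bar F_b(y)\big)^2\lp\Theta/t .
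\]
Apply \eqref{eq:P2} once more, with $z=x$. Then integrate over $b$, using $m(\Lambda)\lp\beta^{-3}|\Lambda|$. We find
\[
\frac1{|\Lambda|}\sum_{y\in B(L^2/4)}\|\phi_{y+x}-\phi_y\|^2\lp(1+N^2/\beta)\,\Theta/t=\ell^{-C_2}\Theta .
\]
Fix $C_2$ so large that $\|\phi_{y+x}-\phi_y\|\le\|\phi_y\|/2$ for at least half of the vertices $y\in B(L^2/4)$.

For such a $y$, run independent copies $Z$ and $Z'$ from $y$ and $y+x$, and put
\[
I=\int_t^{2t}\!\!\int_t^{2t}\sum_{b\in\cI}\frac{1\{Z_s=Z'_{s'}=b\}}{m(b)}\,ds\,ds'.
\]
Then $\bE I=\sum_bm(b)\phi_y(b)\phi_{y+x}(b)\gp\Theta$. By the Markov property,
\[
\bE I^2\le\sum_{a,b}m(a)m(b)\big(\phi_y(a)+\phi_y(b)\big)\big(\phi_{y+x}(a)+\phi_{y+x}(b)\big)G(a,b)^2\lp\Theta .
\]
Here we used \eqref{eq:bubble}, $\phi_{y+x}\lp\Theta/t$ and $\sum_a m(a)\phi_y(a)\le t$. So the walks meet with probability $\gp\Theta\approx\beta(\sqrt\beta+N)^{4-d}$. Apply \eqref{eq:LPS}, average over $y$ and $\omega$, and use translation invariance.
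\end{proof}

\section{High disorder}\label{S:high}

We now study two walks started at a large distance $N=|x-y|$, during their descent. Here we work under $\hP$ and view a walk as an exploration of the environment. Let $v_1=x,v_2,\dots$ be the distinct vertices visited by $X$, in order, and let $e_j$ be the edge by which $v_j$ is first entered. The vertex $v_j$ is determined by independent randomness and the labels of the edges touching $v_1,\dots,v_{j-1}$. Given this information, all other labels are independent and uniform. Put
\[
u_j=\max\{\sqrt j,\ |v_j-x|^2\}.
\]

\begin{lemma}\label{L:schedule}
For every $\beta\ge1$, with probability $1-O(N^{-d})$,
\[
\omega_{e_j}\le p_c+\log^C(N+u_j)\,\big(u_j^{-1}+\beta^{-1}\big)\qquad\text{for all }j\ge2 .
\]
\end{lemma}

\begin{proof}
Assume $x=0$. For each $u\in\{1,2,4,\dots\}$, take $L=N+u$ and $\eps=\ell^{C'}/u+1/\beta$, and consider the indices with $u\le u_j<2u$. If $\eps>\eps_0$, the claim is trivial for them. Otherwise, for large $C'$, Lemma~\ref{L:descent} gives $|W_{p_c+\eps}|\le u^2/2$ and $\diam W_{p_c+\eps}\le\sqrt u/2$. So the walk hits $\cI_{p_c+\eps}$ before it crosses $e_j$. It is still in $B(L^{10})$, because $j\le4u^2$. Hence $\omega_{e_j}\le p_c+\eps+\ell^2/\beta$. The failure probabilities are $O((N+u)^{-d-1})$, and we sum them over $u$.
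\end{proof}

\subsection{Upper bound}

Fix $a\ge1$, and let $\psi(u)=\log^a(N+u)/u$. For large $N$ this function decreases on $[1,\infty)$. The \emph{regular part} of $X$ is $v_1,\dots,v_T$, where $T+1$ is the first index $j$ with $\omega_{e_j}>p_c+\psi(u_j)$. The regular part of $Y$ is defined in the same way.

\begin{lemma}\label{L:early}
For every $\beta\ge1$, the regular parts of $X$ and $Y$ intersect with probability at most $(\log N)^CN^{6-d}$, where $C$ depends on $a$.
\end{lemma}

\begin{proof}
We may replace $T$ by $\min\{T,n\}$, provided that our bounds do not depend on $n$. Write $\mathsf l(r)=\log(N+r)$.

We first study a single walk, started at $x=0$. Let $V$ be a finite set, possibly empty, with $0\notin V$. Condition on the labels of the edges touching $V$, and end the regular part also just before it enters $V$. Let $\mathcal S$ be the union of the critical clusters in $V^c$ of $v_1,\dots,v_T$. Define
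\[
f(z)=\hP(z\in\mathcal S),\qquad\mu(z)=1\{z=0\}+\sum_j\widehat{\E}\big[\psi(u_j);\ j\le T,\ v_j=z\big].
\]
Suppose that $z\in\mathcal S$ is not in the cluster of $0$. Let $b$ be the first visited vertex of its cluster, and let $b$ be entered from $v_i$. Then the edge $\{v_i,b\}$ has its label in $(p_c,p_c+C\psi(u_i)]$, and a $p_c$-open path joins $b$ to $z$ outside $V\cup\{v_1,\dots,v_i\}$. None of these labels has been revealed when $v_i$ is discovered. Summing over $i$ and $b$ gives
\begin{equation}\label{eq:sub}
f\le C\,g*\mu .
\end{equation}
If $V=\emptyset$ and $e\in\partial\mathcal S$ has $e^-=z$, then $e$ is one more unrevealed edge, and its label exceeds $p_c$. So the same argument gives
\begin{equation}\label{eq:sub2}
\hP(e\in\partial\mathcal S,\ \omega_e\le p_c+s)\le Cs\,(g*\mu)(e^-).
\end{equation}

If $k$ of the $v_j$ lie in $B(r)$, then $k\le Cr^d$, and their values $\psi(u_j)$ add up to at most $\sum_{j\le k}\psi(\sqrt j)\le C\mathsf l(r)^a\sqrt k$. By Jensen's inequality,
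\[
\mu(B(r))\le1+C\mathsf l(r)^a\sqrt{f(B(r))}.
\]
Let $A_1=\sup_{r\ge1}\mu(B(r))/(r^2\mathsf l(r)^{2a})$, which is finite because $T\le n$. Summing \eqref{eq:sub} over $B(r)$, with $\mu$ split into dyadic annuli, gives $f(B(r))\le CA_1r^4\mathsf l(r)^{2a}$. Hence $A_1\le1+C\sqrt{A_1}$, and so $A_1\le C$.

Next put $a'=a(d+2)/2$, and let $A_2<\infty$ be the smallest number such that
\begin{equation}\label{eq:point}
(g*\mu)(z)\le A_2\,\mathsf l(\langle z\rangle)^{a'}\langle z\rangle^{4-d}\qquad\text{for all }z .
\end{equation}
Fix $z$, and put $r=\langle z\rangle$ and $\rho=\delta r\,\mathsf l(r)^{-a/2}$ for a small constant $\delta$. By the bound on $A_1$, the vertices $w$ with $\langle w-z\rangle\ge\rho$ contribute at most $C\delta^{2-d}\mathsf l(r)^{a'}r^{4-d}$ to $(g*\mu)(z)$. For the other vertices, $\mu(w)\le\psi(|w|^2)f(w)\le C\mathsf l(r)^ar^{-2}(g*\mu)(w)$. So they contribute at most $C\delta^2A_2\mathsf l(r)^{a'}r^{4-d}$. Thus $A_2\le C\delta^{2-d}+C\delta^2A_2$, and so $A_2\le C$.

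We now turn to the two walks. Let $\mathcal S$ be the set defined above for $X$, with $V=\emptyset$. Condition on the regular part of $X$ and on the labels of the edges touching $\mathcal S$. If $y\notin\mathcal S$, then \eqref{eq:sub} and \eqref{eq:point} apply to $Y$ with $V=\mathcal S$. For the regular parts to intersect, the regular part of $Y$ must reach $e^+$ before it enters $\mathcal S$, for some $e\in\partial\mathcal S$ with $\omega_e\le p_c+\psi(\langle e^--y\rangle^2)$. By \eqref{eq:sub2} and \eqref{eq:point}, the probability of an intersection is at most
\[
\hP(y\in\mathcal S)+C\sum_z\mathsf l(|z-x|)^C\langle z-x\rangle^{4-d}\langle z-y\rangle^{-2}\langle z-y\rangle^{4-d}.
\]
Since $d>6$, this is at most $(\log N)^CN^{6-d}$.
\end{proof}

\subsection{Lower bound}

\begin{lemma}\label{L:highlower}
There is a constant $C$ such that $\hP(x\sim y)\ge(\log N)^{-C}N^{6-d}$ whenever $\beta\ge(\log N)^CN^2$.
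\end{lemma}

\begin{proof}
Take $L=N^3$. We find a critical cluster adjacent to the regions explored by both walks, and then lower two labels so that both walks visit it.

\smallskip
\emph{Step 1: the two regions.} Put $\eps=\ell^{C}N^{-2}$ with $C$ large. By Lemma~\ref{L:descent} there is $\lambda\lp1$ such that, w.o.p., $W=W_{p_c+\eps}$ satisfies
\begin{equation}\label{eq:region}
W\subset B(x,N/4),\qquad|W|\le N^4,\qquad\|\tau_{p_c}1_W\|_\infty\le\lambda .
\end{equation}
Let $n\le N^4$. Suppose that the first visited vertex of $\cI_{p_c+\eps}$ is $v_j$ with $2\le j\le n$, and that it is entered from $v_i$. On the event of Lemma~\ref{L:schedule} we have $p_c<\omega_{e_j}\le p_c+\ell^Ci^{-1/2}$. Also, $v_j$ has an infinite $(p_c+\eps)$-cluster outside $\{v_1,\dots,v_i\}$. Summing over $i$ as for \eqref{eq:sub}, we find that this has probability $\lp\eps\sqrt n$. So we may fix $n\approx N^4$ such that $v_1,\dots,v_n\in W$ with probability at least $9/10$. The same holds for $Y$.

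Let $\mathcal A_p$ and $\mathcal B_p$ be the unions of the $p$-clusters of the first $n$ distinct vertices of $X$ and of $Y$. Let $k=\lceil\ell^{C_3}\rceil$ and $\zeta=\ell^{-C_3}N^{-2}$, where $C_3$ is chosen below. Divide $[p_c+\zeta/2,p_c+\zeta]$ into $k$ equal intervals. By the pigeonhole principle, one of them, say $[p,p']$, is such that the following event $\mathcal G$ has probability at least $1/(2k)$: the sets $\mathcal A_{p'}$ and $\mathcal B_{p'}$ satisfy \eqref{eq:region}, with centres $x$ and $y$ respectively, and
\[
|\mathcal A_{p'}\setminus\mathcal A_p|+|\mathcal B_{p'}\setminus\mathcal B_p|\le2N^4/k .
\]

\emph{Step 2: a cluster adjacent to both.} Condition on the two stopped walks and on the labels of the edges touching $\mathcal A_{p'}\cup\mathcal B_{p'}$, and assume $\mathcal G$. Let $H$ be the complement of these two sets. Its labels are still independent and uniform. The BK inequality and \eqref{eq:region} give
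\[
cn^2N^{2-d}\le\sum_{a\in\mathcal A_{p'},\,b\in\mathcal B_{p'}}\tau_{p_c}(a,b)\le\lambda^2\sum_{e\in\partial\mathcal A_{p'},\,f\in\partial\mathcal B_{p'}}\tau^H_{p_c}(e^+,f^+).
\]
The pairs with $e^-\notin\mathcal A_p$ or $f^-\notin\mathcal B_p$ contribute at most $CN^{10-d}/k$ to the last sum. By the BK inequality and \eqref{eq:MF}, the probability that $e^+$ and $f^+$ lie in the same critical cluster and in an infinite $p'$-cluster is at most $C\zeta\,(g*g)(e^+-f^+)\le C\zeta N^{4-d}$. Summed over all pairs, this is at most $C\ell^{-C_3}N^{10-d}$.

Let $F_{e,f}$ be the event that $\mathcal G$ holds, that $e\in\partial\mathcal A_p\cap\partial\mathcal A_{p'}$ and $f\in\partial\mathcal B_p\cap\partial\mathcal B_{p'}$, that $f^+\in\cC_{p_c}(e^+)$, and that $\cC_{p'}(e^+)$ is finite. Fixing $C_3$ large, we have shown that
\begin{equation}\label{eq:pairs}
\sum_{e,f}\hP(F_{e,f})\gp N^{10-d}.
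\end{equation}

\emph{Step 3: lowering two labels.} Let $E_{e,f}\supset F_{e,f}$ be the event that the following hold, with clusters computed after deleting $e$ and $f$.
\begin{itemize}
\item The walk $X$ enters $\cC_p(e^-)$, and all $p$-clusters that it visits up to and including that time lie in $B(x,N/4)$.
\item The same is true for $Y$, $f^-$ and $B(y,N/4)$.
\item We have $f^+\in\cC_{p_c}(e^+)$, and the four endpoints of $e$ and $f$ have finite $p'$-clusters.
\end{itemize}
On this event neither walk visits an endpoint of $e$ or $f$ before its entrance time. So $\bP(E_{e,f})$ does not depend on $\omega_e$ or $\omega_f$. Hence the event $E'_{e,f}=E_{e,f}\cap\{\omega_e,\omega_f\in(p_c,p]\}$ has probability at least $(\zeta/2)^2\,\hP(F_{e,f})$.

The events $E'_{e,f}$ are disjoint. Indeed, on $E'_{e,f}$ the entrance point $a$ of $X$ is its first vertex whose $p$-cluster in the full lattice is not contained in $B(x,N/4)$. The entrance point $b$ of $Y$ is identified in the same way. List, from $a$ to $b$, the edges that have labels above $p_c$ and are pivotal for the $p$-open connection between $a$ and $b$. Then $e$ is the last one that touches $B(x,N/4)$, and $f$ is the next one. By \eqref{eq:pairs}, the union of the events $E'_{e,f}$ has probability $\gp N^{6-d}$.

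On $E'_{e,f}$, the vertices $a$, $b$ and $e^-$ lie in one $p$-cluster, and $\cC_{p'}(e^-)$ is finite. By \eqref{eq:crude}, w.o.p.\ it has at most $L^3$ vertices. If the constant in the lemma is large, then $\beta(p'-p)\ge\ell^2$. Apply Lemma~\ref{L:barrier} at the two entrance times, with $V=\cC_{p'}(e^-)\setminus\{e^-\}$. It shows that both walks visit $e^-$, except with negligible probability. We conclude by \eqref{eq:LPS}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

For $\beta\le(\log N)^CN^2$, the lower bound follows from Lemma~\ref{L:lowlower}. For larger $\beta$ it is Lemma~\ref{L:highlower}.

For the upper bound we start the walks at $0$ and $x$ and use \eqref{eq:LPS}. Put $L_0=(N+\beta)^2$ and $L_{k+1}=L_k^2$. Let $\mathcal M_k$ be the event that the walks meet when each is killed on leaving $B(L_k^2/2)$. These events increase to the event that the walks meet.

Let $k\ge1$, and take $L=L_k$ in Section~\ref{S:low}. On $\mathcal M_k\setminus\mathcal M_{k-1}$, one of the walks visits the meeting point after leaving $B(L/2)$. By Lemma~\ref{L:unit}, this happens after $\sigma_t$ with $t=\ell^{-C}L^2/\beta$, except with negligible probability. So Lemma~\ref{L:late} gives
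\[
\sum_{k\ge1}\hP(\mathcal M_k\setminus\mathcal M_{k-1})\le\sum_{k\ge1}(\log L_k)^C\beta L_k^{4-d}\le CN^{4-d}.
\]

Now take $L=L_0$, so that $\ell=2\log(N+\beta)$. By Lemma~\ref{L:late}, a meeting at which one of the walks is past its time $\sigma_{t_0}$ has probability at most $\ell^C\beta(\sqrt\beta+N)^{4-d}$. This is at most $(\log N)^{C}N^{4-d}\min\{\beta,N^2\}$. For $\beta>N^2$ we used here that $(\log\beta)^C\beta^{3-d/2}$ is eventually decreasing.

It remains to consider the two walks up to their times $\sigma_{t_0}$. By Lemma~\ref{L:unit}, except with negligible probability, all vertices visited in that period have $u_j\le\ell^{C_4}\beta$. If $N^2>4\ell^{C_4}\beta$, these parts of the walks cannot meet. Suppose that $N^2\le4\ell^{C_4}\beta$. Whenever $\beta<u_j\le\ell^{C_4}\beta$, we have $\beta^{-1}\le(2\log(N+u_j))^{C_4}/u_j$. So by Lemma~\ref{L:schedule}, if $a$ is large, then with probability $1-O(N^{-d})$ these vertices belong to the regular parts. Lemma~\ref{L:early} bounds the probability of a meeting by $(\log N)^CN^{6-d}$. This is the required bound when $\beta\ge N^2$. When $\beta<N^2$ it is also the required bound, since then $N^2\le(\log N)^C\beta$. \qed

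\end{document}
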